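\documentclass[11pt,leqno]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathbb V}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ol}{\overline}
\newcommand{\step}[2]{\par\vspace{2mm}\noindent\textbf{Step~#1.} {\it #2}\par\vspace{2mm}\noindent}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
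\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{art}[theorem]{}

\begin{document}

\title{Small points and Betti slopes in abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative Bogomolov conjecture, over bases of any dimension, for divisor classes on families of covers of the line which have a free branch point and irreducible monodromy. It follows from a slope inequality for the Betti map of a non-degenerate section with small points, valid in every abelian scheme over a number field. A single tangent direction whose Kodaira--Spencer class has small rank already gives a lower bound for the dimension of a subvariety with small points.
\end{abstract}

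\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi\colon\A\to S$ be an abelian scheme of relative dimension $g$ over a smooth variety over $\Qb\subset\C$. Let $\hat h$ be the fibrewise N\'eron--Tate height given by a symmetric, relatively ample line bundle. We say that a subvariety $X\subset\A$ \emph{has small points} if
\[\{x\in X(\Qb)\mid \hat h(x)\leq\varepsilon\}\]
is Zariski dense in $X$ for every $\varepsilon>0$. Assume that $X$ dominates $S$ and that its generic fibre lies in no proper algebraic subgroup. The \emph{relative Bogomolov conjecture} of Dimitrov--Gao--Habegger \cite[Conjecture~1.2]{DGH22} predicts that
\[\text{$X$ has small points}\quad\Longrightarrow\quad\dim X\geq g.\]
For sections over a curve, the question goes back to Zhang \cite{ZhaICM}.

When $S$ is a point, this is the theorem of Ullmo \cite{Ull} and Zhang \cite{Zha98}, which rests on the equidistribution theorem of Szpiro--Ullmo--Zhang \cite{SUZ}. Equidistribution in families was established by K\"uhne \cite{Kuh21}, and on arbitrary quasi-projective varieties by Yuan--Zhang \cite{YZ}. Biswas--Cai \cite{BC} extended it to function fields of several variables, and Guo--Shang--Yang--Yuan \cite{GSYY} to the fully transcendental valuations of finitely generated fields.

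Equidistribution has given the conjecture for fibred products of elliptic curves, by DeMarco--Mavraki \cite{DM} and K\"uhne \cite{Kuh23}. These are the results closest to ours. The Bogomolov theorems over adelic curves and globally valued fields \cite{CM,LLY} control subvarieties of positive dimension of a single abelian variety, and say nothing about sections. For torsion points the conjecture is a theorem of Gao--Habegger \cite{GH}, which followed work of Masser--Zannier \cite{MZ}. For small points it is open; see \cite{ND} for a recent account. One difficulty is that the usual proofs compare two equilibrium measures. A section of a simple abelian scheme of Picard number one carries only one.

In this paper we treat families of this kind. We say that $\A/S$ has \emph{irreducible monodromy} if every subgroup of finite index in $\pi_1(S(\C))$ acts irreducibly on $H_1(A_t,\R)$. The geometric generic fibre is then simple, so the hypothesis on $X$ means that $X$ is not torsion.

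Let $\mathcal C\to S$ be a smooth projective family of curves of genus $g$, let $\phi\colon\mathcal C\to\P^1_S$ be a finite $S$-morphism, and let $\mathfrak d$ be a relative divisor of degree zero. Let $\Omega$ be an algebraic closure of $\Qb(S)$. A \emph{free branch point} of $(\phi,\mathfrak d)$ is given by a simple ramification point $R\in\mathcal C(\Omega)$ and a $\Qb$-derivation $\partial$ of $\Omega$ such that $\partial\phi(R)\neq0$, while $\partial\phi(P)=0$ for all other ramification points $P$ and all $P$ in the support of $\mathfrak d$. Here $\partial\infty=0$. Nothing is assumed about the other directions in $S$.

\begin{mainthm}\label{A}
Assume that $(\phi,\mathfrak d)$ has a free branch point and that the Jacobian $\A$ of $\mathcal C/S$ has irreducible monodromy.
\begin{enumerate}
\item The relative Bogomolov conjecture holds for the section $[\mathfrak d]$: if $[\mathfrak d]$ is not torsion and $\dim S<g$, then there is $\varepsilon>0$ such that
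\[\{t\in S(\Qb)\mid\hat h([\mathfrak d_t])\leq\varepsilon\}\]
is not Zariski dense in $S$.
\item A non-torsion subvariety $X\subset\A$ which dominates $S$ and has small points satisfies $\dim X\geq g/2$.
\end{enumerate}
\end{mainthm}

For example, the theorem applies to the curves $y^2=(x-t)f_z(x)$, where $f_z$ is an arbitrary family of square-free polynomials; see Example~\ref{ex:hyper}.

The key step holds with no assumption on the monodromy. Let $s$ be a section of $\A/S$. Differentiating its Betti coordinates gives a linear map $u\colon T_tS\to\Lie\,A_t$, which is real analytic in $t\in S(\C)$ but in general not holomorphic. We call $s$ \emph{non-degenerate} if $u$ is injective at some point. Its \emph{Betti slope} is
\[\mu(s)=\max_{\V'\neq0}\frac{\dim_\R\bigl(\V'_t\cap u(T_tS)\bigr)}{\dim_\R\V'_t},\]
where $\V'$ runs through the real sub-local systems of $H_1(A_t,\R)=\Lie\,A_t$ and $t$ is general. Let $\F\subset T_S$ and $W\subset\Lie(\A/S)$ be algebraic subbundles over $\Qb$. We say that $W$ \emph{bounds} $\F$ if $u(\F)\subset W$ for every embedding of $\Qb$ into $\C$.

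\begin{mainthm}\label{B}
Let $s$ be a non-degenerate section whose image has small points. If $W$ bounds $\F$, then
\[\rk\F\leq\mu(s)\cdot\rk W.\]
\end{mainthm}

For a constant abelian variety, this amounts to the theorem of Ullmo and Zhang (Remark~\ref{rmk:UZ}). In a family, the Kodaira--Spencer map supplies bundles $W$, and we obtain the following bounds.

\begin{mainthm}\label{C}
Assume that $\A/S$ has irreducible monodromy. Let $X\subset\A$ be a non-torsion subvariety which dominates $S$ and has small points.
\begin{enumerate}
\item If some tangent vector at the geometric generic point of $S$ has a Kodaira--Spencer class of rank $\rho\geq1$, then $\dim X\geq g/(\rho+1)$.
\item If an imaginary quadratic field acts on $\A$ up to isogeny with signature $(r,r')$, then $\dim X\geq r'/(r+1)$.
\end{enumerate}
\end{mainthm}

We do not prove the whole conjecture. For instance, over a curve with invertible Kodaira--Spencer map, our construction only gives $W=\Lie(\A/S)$, and then Theorem~\ref{B} is empty. The proof also needs an archimedean place, so it does not cover the function fields of \cite{BC}.

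The idea of the proof is as follows. For large $N$, the section $Ns$ looks locally like a linear subspace, nearly parallel to $u(T_tS)$. We construct a small section $F$ of a line bundle which vanishes along $Ns$ and varies slowly in the base. If the slope inequality failed, $W$ would contain algebraic vectors unusually close to $u(T_tS)$. The product formula at the small points would then force $F$ to vanish to a much higher order along these vectors. This makes $F$ tiny on a set which is too large to be compatible with equidistribution.

Several ingredients have a history. Xie--Yuan \cite{XY} rescale sections of large height to linear entire curves. Auxiliary sections were used for the Bogomolov problem by David--Philippon \cite{DP} and Amoroso--David \cite{AD}. Extrapolation along a one-parameter subgroup comes from transcendence theory; compare \cite{Bost}. The relation between the Betti and Kodaira--Spencer maps was studied by Andr\'e--Corvaja--Zannier \cite{ACZ}. Our use of slopes together with the non-divergence theorem of Kleinbock--Margulis \cite{KM} follows \cite{ABRS}.

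\subsection*{Organization of the paper}
Section~\ref{sec:betti} studies the Betti slope and its effect on periods. Section~\ref{sec:local} recalls what we need about adelic line bundles and proves the local estimates. Theorem~\ref{B} is proved in Section~\ref{sec:slope}, and Theorems~\ref{A} and~\ref{C} in Section~\ref{sec:app}.

\subsection*{Notation}
Varieties are integral and quasi-projective. A sequence of points is \emph{generic} if every proper closed subset contains only finitely many of its terms. Heights are absolute. We write $A_t$ for the fibre of $\A$ at $t$, $\Lie_t$ for its Lie algebra, and $T_x$ for translation by a point or section $x$. We fix a symmetric, rigidified, relatively ample line bundle $L$ on $\A$ and write $\deg L$ for its degree on a fibre. The \emph{Levi form} of a smooth hermitian metric is the complex Hessian of $-\log\|\sigma\|$, where $\sigma$ is a local holomorphic frame.

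\section{The Betti map}\label{sec:betti}

In this section, $S$ is a smooth complex variety of dimension $d\geq1$ and $s$ is a section of $\A/S$.

\subsection{The Betti slope}

\begin{art}\label{betti}
Let $\Lambda_t\subset\Lie_t$ be the period lattice, and let $\V$ be the local system $\Lambda\otimes\R$. Over a simply connected open set $\Delta$ we have a real analytic trivialization $\A_\Delta\simeq\Delta\times(\V/\Lambda)$, whose constant sections are holomorphic. Projection along these sections defines $\C$-linear maps
\[\pr\colon T_x\A\to\Lie_{\pi(x)},\]
which are compatible with addition and with base change. The canonical metric of $L$ has Levi form $\|\pr(\cdot)\|^2$. Here $\|\cdot\|$ is the hermitian norm on $\Lie_t$ given by the polarization, suitably scaled; see \cite[\S2]{DGH21} and \cite[\S6.2]{YZ}. The covolume of $\Lambda_t$ for this norm is independent of $t$.

We set $u=\pr\circ ds$ and $U_t=u(T_tS)$. A point $t$ is \emph{non-degenerate} if $u$ is injective at $t$. From now on we assume that such a point exists. The degenerate points then form a proper real analytic subset.
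\end{art}

\begin{definition}
Trivialize $\V$ on the universal cover of $S$. For a real subspace $V'$ of its fibre, let $r(V')$ be the generic value of $\dim_\R(V'\cap U_t)$. By analyticity, it can be computed on any non-empty open set. We put
\[\mu=\max_{V'\neq0}\frac{r(V')}{\dim_\R V'}.\]
This number does not change under \'etale base change, and $d/g\leq\mu\leq1$.
\end{definition}

\begin{lemma}\label{slope}
The maximum is attained by a sub-local system of $\V$. Hence $\mu=\mu(s)$, and $\mu=d/g$ if $\V$ is irreducible.
\end{lemma}

\begin{proof}
We have $r(V'+V'')+r(V'\cap V'')\geq r(V')+r(V'')$. So if $V'$ and $V''$ attain the maximum, then so does $V'+V''$. There is therefore a unique largest subspace which attains it. As $r$ is invariant under monodromy, so is this subspace.
\end{proof}

\subsection{Periods near the Betti image}

\begin{art}
Let $0<\beta<1$. For $x\in\Lie_t$, write $x=x_U+x_\perp$ with $x_U\in U_t$ and $x_\perp\perp U_t$, and set
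\[\|x\|_\beta^2=\beta^2\|x_U\|^2+\|x_\perp\|^2.\]
Thus $\beta\|x\|\leq\|x\|_\beta\leq\|x\|$.
\end{art}

\begin{lemma}\label{periods}
There are a closed coordinate ball $B\subset S$ of non-degenerate points and a constant $c_0>0$ with the following property. For every $\beta\in(0,1)$, the set of $t\in B$ such that
\begin{equation}\label{eq:periods}
\|\lambda\|_\beta\geq c_0\beta^\mu\quad\text{for all }\lambda\in\Lambda_t\setminus\{0\}
\end{equation}
has at least half the Lebesgue measure of $B$.
\end{lemma}

\begin{proof}
Work near a non-degenerate point and trivialize $\Lambda$. For $\mathbf w\in\bigwedge^j\V$, let $\mathbf w_i(t)$ be its component in $\bigwedge^iU_t\otimes\bigwedge^{j-i}U_t^\perp$, where exterior powers are taken over $\R$. If $\mathbf w$ is the exterior product of a basis of a subgroup of $\Lambda$, then the covolume $\psi(t)$ of this subgroup for the norm $\beta^{-\mu}\|\cdot\|_\beta$ satisfies
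\[\psi(t)^2=\sum_i\beta^{2(i-\mu j)}\|\mathbf w_i(t)\|^2.\]

We use \cite[Theorem~5.2]{KM}. Suppose that all the functions $\psi$ are $(C,\alpha)$-good on the concentric ball $3^{2g}B$, and that $\sup_B\psi\geq\rho$ for some $\rho\leq1/(2g)$. The theorem then states that, for $\varepsilon\leq\rho$, the proportion of $t\in B$ where the lattice has a non-zero vector of norm less than $\varepsilon$ is at most $C'(\varepsilon/\rho)^\alpha$. Here $C'$ depends only on $C$, $d$ and $g$. It suffices to verify both conditions uniformly in $\beta$.

All the functions $\psi^2$ lie in one finite-dimensional space of real analytic functions, which does not depend on $\beta$. By \cite[Proposition~3.4]{KM}, they are $(C,\alpha)$-good with uniform constants if $B$ is small enough. The same then holds for their square roots.

Now let $\mathbf w\neq0$ be a real decomposable $j$-vector, corresponding to a subspace $V'$. The least $i$ with $\mathbf w_i(t)\neq0$ is $\dim(V'\cap U_t)$. For some $t\in B$ this equals $r(V')\leq\mu j$. Hence
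\[\mathbf w\longmapsto\max_{t\in B}\sum_{i\leq\mu j}\|\mathbf w_i(t)\|^2\]
is continuous, homogeneous and positive on non-zero decomposable vectors. By compactness of the Grassmannian, it has a positive lower bound on the integral ones. This is also a lower bound for $\sup_B\psi^2$, whatever $\beta$ is.
\end{proof}

\section{Heights and local estimates}\label{sec:local}

\subsection{Adelic line bundles}

\begin{art}\label{YZ}
Let $Z$ be a smooth $n$-dimensional variety over a number field. We regard $Z$ as a scheme over $\Q$. Thus $Z(\C)$ includes all embeddings of the number field, and conjugates of points are taken over $\Q$. For an adelic line bundle $\ol D$ on $Z$, a section is \emph{small} if its norm is at most $1$ everywhere on the Berkovich space $Z^\an$ over $\Z$. The small sections form a finite set $\widehat H^0(Z,\ol D)$. We write $\ol D(\eta)$ for $\ol D$ with its archimedean metrics multiplied by $e^{-\eta}$, and $\deg\widetilde D$ for its geometric degree.

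We use the following results for a nef $\ol D$.
\begin{enumerate}[label=\it(\alph*)]
\item\label{HS} (\cite[Theorem~5.2.2]{YZ}) As $m\to\infty$, we have
\[\log\#\widehat H^0(Z,m\ol D)=\frac{\ol D^{n+1}}{(n+1)!}m^{n+1}+o(m^{n+1}).\]
\item\label{degree} (\cite[\S5.4]{YZ}, \cite{Guo}) Each component of $Z(\C)$ has the same mass for $c_1(\ol D)^n$, and the total mass is $\deg\widetilde D$.
\item\label{equi} (\cite[\S5.3, Theorem~5.4.3]{YZ}) Assume that $\deg\widetilde D>0$, and let $(z_i)$ be a generic sequence with $h_{\ol D}(z_i)\to0$. Then $\ol D^{n+1}=0$. The conjugates of $z_i$ equidistribute in $Z(\C)$ for the probability measure $c_1(\ol D)^n/\deg\widetilde D$. Moreover, the height of $z_i$ with respect to any adelic line bundle is bounded.
\end{enumerate}
By \cite[\S6.1]{YZ}, $L$ extends to a nef adelic line bundle $\ol L$ on $\A$ with $[N]^*\ol L=N^2\ol L$. It has the canonical metric on every fibre, and $h_{\ol L}=\hat h$.
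\end{art}

\subsection{Norms on the Lie algebra}

\begin{art}\label{norms}
Let $\A/S$ be defined over a number field. By Gabber's lemma \cite{Del}, after replacing $S$ by a variety \'etale over it, $\A$ extends to a semi-abelian scheme $\mathcal G$ over a projective model of $S$ over $\Z$. The vector bundle $\Lie(\mathcal G)$ defines a norm on $\Lie_t$ at each non-archimedean $t\in S^\an$. At complex points we use the norm of \ref{betti}.

Shrink $S$ so that it is closed in an affine space with coordinates $X_1,\dots,X_a$, and so that $\Lie(\A/S)$ has a frame $e_1,\dots,e_g$. At non-archimedean points, the norm comes from a projective model. At complex points, the norms of the frame and of its dual grow at most polynomially; see \cite[Chapter~V, \S4]{FC}. Hence
\begin{equation}\label{eq:frame}
\Bigl|\log\bigl\|\textstyle\sum_la_le_l\bigr\|-\log\max_l|a_l|\Bigr|\leq g_M\qquad\text{on }S^\an.
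\end{equation}
Here $g_M$ is a large integer multiple of $\log\max(1,|X_1|,\dots,|X_a|)$, plus non-negative constants at finitely many places. We arrange that $g_M\geq1$ at complex points. The function $g_M$ is the Green function of a nef adelic line bundle $\ol M$ whose underlying line bundle is $\OO_S$.
\end{art}

\subsection{Weighted orders}

\begin{art}
Let $F$ be a section of a line bundle $D$ on an abelian variety in characteristic $0$, and let $q\geq1$ be an integer. Complete a non-zero tangent vector $v$ at the origin to a basis $v,f_2,\dots,f_g$. Trivialize $D$ formally at the origin and write
\[F\bigl(\exp(\zeta v+\textstyle\sum_ly_lf_l)\bigr)=\sum_{j,I}c_{j,I}\,\zeta^jy^I.\]
The \emph{weight} of $(j,I)$ is $j+q|I|$, and $\ord_vF$ is the least weight of a non-zero coefficient. It depends only on $q$ and on the line spanned by $v$, and it is upper semicontinuous in algebraic families. For $q=1$ it is the usual order at the origin. If $\nu\leq\ord_vF$, the coefficients of weight $\nu$ are elements of the fibre $D_0$ which do not depend on the trivialization. We use the same terms for sections over a ball in $\C^g$.
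\end{art}

\begin{lemma}\label{padic}
Let $t\in S^\an$ be non-archimedean and let $x\in A_t$. Let $F$ be a section of $T_x^*L^{\otimes m}$ on $A_t$ with $\|F\|\leq1$ for the canonical metric. If $c_{j,I}$ has weight $\nu\leq\ord_vF$, then
\[\|c_{j,I}\|\leq\kappa^{j+|I|}\,\|v\|^j\prod_l\|f_l\|^{I_l}.\]
Here $\kappa=|p|^{-1/(p-1)}$ if the residue characteristic is a prime $p\leq q$, and $\kappa=1$ otherwise.
\end{lemma}

\begin{proof}
After extending the field and rescaling, we may assume that $v$ and the $f_l$ have norm $1$. Let $G$ be the formal group of $\mathcal G$ at $t$. Its points form the open unit ball. In Raynaud's uniformization, the canonical metric is a model metric pulled back from the part with good reduction, multiplied by a function of the tropicalization; see \cite{BL} and \cite[\S4]{Gub}. So $L$ has a frame of constant norm on $x+G$. In this frame, $F$ is a power series with integral coefficients.

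The terms of degree $n$ in the exponential of $G$ become integral after multiplication by $n!$. In residue characteristic $p$, the exponential therefore maps the open ball of radius $|p|^{1/(p-1)}$ into $G$. This proves the bound when $p\leq q$.

Otherwise, the truncation $E(\zeta)$ of $\exp(\zeta v)$ in degrees at most $q$ is integral. Hence so is $\Theta(\zeta,y)=E(\zeta)+_G\sum_ly_lf_l$. We have
\[\log_G\Theta=\zeta v+\textstyle\sum_ly_lf_l+(\text{terms of weight}>q).\]
Thus $F\circ\Theta$, which is integral, has the same coefficients of weight $\nu$ as $F\circ\exp$.
\end{proof}

\begin{lemma}\label{schwarz}
Let $\|\cdot\|_*$ be a hermitian norm on $\C^g$, and let $G$ be a holomorphic section of a hermitian line bundle on its open unit ball. Assume that $\|G\|\leq1$ and that $\log\|G(x)\|+a\|x\|_*^2$ is plurisubharmonic, where $a\geq0$. Let $\nu\leq\ord_vG$.
\begin{enumerate}
\item If $0<r<1/g$, then every coefficient of weight $\nu$ satisfies
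\[\log\|c_{j,I}\|\leq j\log\|v\|_*+\sum_lI_l\log\|f_l\|_*+(j+|I|)\log\frac1r+ag^2r^2.\]
\item Let $x=x_1+x_2$ with $x_1\in\C v$, $x_2\perp v$ and $\|x\|_*<1/3$. Then
\[\log\|G(x)\|\leq7a\Bigl(\frac{\|x_1\|_*^2}q+\|x_2\|_*^2\Bigr)-\frac\nu q.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $x_1\in\C v$ and any $x_2$, put $x(\sigma)=\sigma x_1+\sigma^qx_2$. Then $G(x(\sigma))$ vanishes to order at least $\nu$ at $\sigma=0$. So the function
\[\psi(\sigma)=\log\|G(x(\sigma))\|+a\|x(\sigma)\|_*^2-\nu\log|\sigma|\]
is subharmonic on any disc about $0$ on which it is defined.

For (1), take $x_1=\zeta v$ and $x_2=\sum y_lf_l$, where $\|\zeta v\|_*\leq r$ and $\|y_lf_l\|_*\leq r$. The maximum principle on $|\sigma|\leq1$ gives $\psi(0)\leq ag^2r^2$. Now $\psi(0)$ is the logarithm of the norm of the part of weight $\nu$, evaluated at $(\zeta,y)$. We conclude by Cauchy's inequality on this polydisc.

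For (2), compare $\psi(1)$ with the values of $\psi$ on $|\sigma|=e^{1/q}$. By orthogonality,
\[\log\|G(x)\|\leq a(e^{2/q}-1)\|x_1\|_*^2+a(e^2-1)\|x_2\|_*^2-\nu/q.\]
Finally, $e^{2/q}-1\leq(e^2-1)/q\leq7/q$.
\end{proof}

On a complex fibre, Lemma~\ref{schwarz} applies to $F\circ\exp$ for any section $F$ of $T_x^*L^{\otimes m}$ with $\|F\|\leq1$. In that case $\|\cdot\|_*=\|\cdot\|$ and $a=m$.

\section{The slope inequality}\label{sec:slope}

\subsection{Setting}

\begin{art}
We keep the hypotheses of Theorem~\ref{B}. Put $d=\dim S$, $n=g+d$, $k=\rk\F$ and $w=\rk W$. We assume that $k>\mu w$ and derive a contradiction.

The hypotheses are stable under \'etale base change. So we may assume that everything is defined over a number field $K$, that we are in the situation of \ref{norms}, and that $e_1,\dots,e_w$ span $W$.

Let $\ol H=s^*\ol L$. It is nef, and its Levi form is $\|u(\cdot)\|^2$. By \ref{YZ}\ref{degree}, we have $\deg\widetilde H>0$, and $s$ is non-degenerate on every component of $S(\C)$. Choose a generic sequence $(t_i)$ with $\hat h(s(t_i))\to0$. By \ref{YZ}\ref{equi}, we have $\ol H^{d+1}=0$ and $h_{\ol M}(t_i)=O(1)$. The conjugates of $t_i$ equidistribute for
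\[\mathsf m=c_1(\ol H)^d/\deg\widetilde H.\]
This measure gives no mass to the degenerate points, and it has positive smooth density elsewhere.
\end{art}

\begin{art}
Fix a rational number $\gamma$ and a real number $\delta\in(0,1/2)$ such that
\begin{equation}\label{eq:gamma}
\frac wk<\gamma<\frac1\mu,\qquad(1-\delta)\gamma\Bigl(\frac kw-2\delta\Bigr)>1.
\end{equation}
Let $\tau>0$ be a small rational number such that $\tau^\gamma$ is rational, and put
\[\beta=\tau^{\gamma/2},\qquad\ell=\lceil\log(1/\tau)\rceil,\qquad q=\ell^2,\qquad\theta=\tau^g\beta^{-2d}.\]
Since $\gamma<1/\mu\leq g/d$, the number $\theta$ is a fixed positive power of $\tau$. We choose $\tau$ first, then a large integer $N$, and then a large and divisible integer $m$. The constants $c_1,c_2,\dots$ are positive and independent of $\tau$, $N$ and $m$.

Put $b=N^2\beta^2/(1-\beta^2)$ and
\[\ol D=T_{Ns}^*\ol L+b\,\pi^*\ol H.\]
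This adelic $\Q$-line bundle is nef. Its restriction to the zero section is $(N^2+b)\ol H=b\beta^{-2}\ol H$. The Levi form of the first summand has rank $g$ everywhere. Hence $c_1(\ol D)^n$ is a multiple of the measure $\mathsf m_\A$ obtained by integrating the Haar probability measures of the fibres against $\mathsf m$, and
\[\deg\widetilde D=\binom ng\,b^d\deg L\,\deg\widetilde H.\]
By adding suitable torsion points to $-Ns(t_i)$, we obtain a generic sequence $(x_i)$ in $\A$ with $h_{\ol D}(x_i)\to0$. Therefore $\ol D^{n+1}=0$, and the conjugates of $x_i$ equidistribute for $\mathsf m_\A$.
\end{art}

\subsection{Proof of Theorem~\ref{B}}

We proceed in five steps.

\step{1}{Short algebraic vectors in $W$.}
Equip $W_{t_i}$ with the norms of \ref{norms} at the finite places, and with $\|\cdot\|_\beta$ at the archimedean places. Write $h_\beta(v)$ for the normalized sum of the logarithms of the norms of $v$. At a non-degenerate complex point we have $\dim_\C(W\cap U)\geq k$. Hadamard's inequality then gives
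\[\|e_1\wedge\dots\wedge e_w\|_\beta\leq\beta^k\|e_1\wedge\dots\wedge e_w\|.\]
The proportion of non-degenerate conjugates of $t_i$ tends to $1$. So, by \eqref{eq:frame}, the normalized Arakelov degree of $W_{t_i}$ is at least $(k-o(1))\log(1/\beta)-w\,h_{\ol M}(t_i)$.

The absolute Siegel lemma \cite{RT,Zha95} states that a hermitian vector bundle of rank $w$ and normalized degree $\Delta$ contains a non-zero $\Qb$-vector of height at most $-\Delta/w+w$. For large $i$ we thus find $0\neq v_i\in W_{t_i}(\Qb)$ with
\begin{equation}\label{eq:short}
h_\beta(v_i)\leq-\Bigl(\frac kw-\delta\Bigr)\log\frac1\beta+c_1.
\end{equation}

Let $p_i=(t_i,[v_i])$, a point of the bundle of lines in $W$. By \eqref{eq:frame} and \eqref{eq:short}, the Weil heights of the $p_i$ are bounded. After passing to a subsequence, $(p_i)$ is generic in a locally closed $K$-subvariety $Y$. This variety dominates $S$. After shrinking it, we may assume that it is affine and smooth over $S$.

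Embed $Y$ as a closed subvariety of an affine space. The height of $p_i$ in this embedding is bounded. So the proportion of its conjugates having a coordinate of absolute value greater than $R$ tends to zero as $R\to\infty$, uniformly in $i$. Combining this with the equidistribution of the $t_i$, we find a compact set $\K\subset Y(\C)$ such that:
\begin{enumerate}[label=\it(K\arabic*)]
\item $\K$ lies over non-degenerate points;
\item\label{K2} for large $i$, it contains a proportion at least $1-\delta$ of the conjugates of $p_i$;
\item\label{K3} its image in $S(\C)$ contains a set of $\mathsf m$-measure at least $c_2$ on which \eqref{eq:periods} holds.
\end{enumerate}
For the last condition we enlarge $\K$. This is possible by Lemma~\ref{periods}, applied on the component given by $K\subset\Qb\subset\C$, because the image of $Y(\C)$ is open and has full measure. Note that $Y$ and $\K$ do not depend on $N$.

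\step{2}{There is a constant $c_3$ such that the following holds with $\eta=c_3\theta\tau\ell$. If $N$ is large, then for some $m$ there is a non-zero small section $F$ of $m\ol D(\eta)$ which vanishes to order at least $\tau m$ along the zero section.}
Whatever $c_3$ is, we have $\eta\leq\tau$ for small $\tau$. Put
\[\Gamma=\widehat H^0\bigl(\A,m\ol D(\eta/2)\bigr),\qquad\ol E=b\beta^{-2}\ol H+\tau\ell\,\ol M.\]
For large $m$, the difference $F$ of two elements of $\Gamma$ is a small section of $m\ol D(\eta)$.

Suppose that such a difference vanishes to order at least $j<\tau m$ along the zero section. Its Taylor coefficients of degree $j$ in the frame $e_1,\dots,e_g$ are sections of $mb\beta^{-2}H$ on $S$. Apply Lemmas~\ref{padic} and~\ref{schwarz}(1) on the fibres, with all weights equal to $1$ and $r=\sqrt\tau$. The logarithms of the norms of these coefficients are at most $\tau m\,g_M$ at non-archimedean points, and at most
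\[\tau m\bigl(g_M+1+\tfrac\ell2+g^2\bigr)\leq\tau m\,\ell\,g_M\]
at complex points. So the coefficients lie in $\widehat H^0(S,m\ol E)$.

We now apply the pigeonhole principle one degree at a time. Suppose that $\Gamma_j\subset\Gamma$ is a subset whose differences vanish to order at least $j$. Fix $F_j\in\Gamma_j$, and let $\Gamma_{j+1}$ be a largest fibre of the map which sends $F'\in\Gamma_j$ to the coefficients of degree $j$ of $F'-F_j$. Starting from $\Gamma_0=\Gamma$, we obtain the required $F$ as soon as
\[\log\#\Gamma>\binom{\tau m+g-1}g\log\#\widehat H^0(S,m\ol E).\]
Divide both sides by $m^{n+1}/(g!\,d!)$ and let $m\to\infty$. By \ref{YZ}\ref{HS} and $\ol D^{n+1}=0$, the left side tends to
\[\tfrac12\eta\,b^d\deg L\,\deg\widetilde H.\]
Since $\ol H^{d+1}=0$, the right side tends to
\[\frac{\tau^g\,\ol E^{d+1}}{d+1}=\theta\tau\ell\,b^d\,\bigl(\ol H^d\cdot\ol M\bigr)+O(b^{d-1}),\]
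where the error term is for fixed $\tau$ and $N\to\infty$. So it suffices to take
\[c_3=1+\frac{2\,\ol H^d\cdot\ol M}{\deg L\,\deg\widetilde H}.\]

Below, $\|F\|$ is the norm for $m\ol D$. Thus $\|F\|\leq e^{m\eta}$ at complex points, and $\|F\|\leq1$ at non-archimedean points. From now on, weighted orders are taken with $q=\ell^2$. Let $\nu$ be the value of $\ord_v(F|_{A_t})$ at the generic point $(t,[v])$ of $Y$. It is finite, and $\ord_v(F|_{A_t})\geq\nu$ at every point of $Y$.

\step{3}{If $N$ is large, the following holds for all $(t,[v])\in\K$ and all $x_0\in\Lie_t$ with $\|x_0\|_\beta<1$. There is a holomorphic map $\Psi$ from the unit ball of $\|\cdot\|_\beta$ to $\A(\C)$ such that:
\begin{enumerate}[label=\it(\roman*)]
\item $\Psi(x_0)=\exp_t(x_0)$;
\item $\log\|F(\Psi(x))\|+2m\|x\|_\beta^2$ is plurisubharmonic;
\item $\ord_v(F\circ\Psi)\geq\nu$. If $x_0=0$, then $F\circ\Psi$ and $F\circ\exp_t$ have the same coefficients of weight $\nu$.
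\end{enumerate}}
Cover $\K$ by finitely many relatively compact coordinate charts in which $Y\to S$ is a projection $(t,z)\mapsto t$. On each chart, choose holomorphically varying isomorphisms $\Theta(t,z)\colon\C^g\to\Lie_t$ which send the first basis vector into the line given by $(t,z)$. For a point $(t,z)$ of $\K$, define
\[\Phi(\xi,x)=\exp_{t+\xi/N}\bigl(\Theta(t+\xi/N,z)\,\Theta(t,z)^{-1}x\bigr),\qquad\xi\in\C^d,\quad x\in\Lie_t.\]
For large $N$, this is defined on any given bounded set of $(\xi,x)$.

At a tangent vector $\mathsf x$ of $\A$ lying over $\ol{\mathsf x}$, the Levi form of $\ol D$ equals
\[\|\pr(\mathsf x)+Nu(\ol{\mathsf x})\|^2+b\,\|u(\ol{\mathsf x})\|^2.\]
The vector $d\Phi(\xi',x')$ lies over $\xi'/N$, and its image under $\pr$ tends to $x'$ as $N\to\infty$. Hence the Levi form of $\Phi^*\ol D$ tends to the constant form
\[Q(\xi',x')=\|x'+u_t(\xi')\|^2+\frac{\beta^2}{1-\beta^2}\|u_t(\xi')\|^2.\]
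The convergence is uniform for $(\xi,x)$ bounded and $(t,z)\in\K$.

Since $u_t$ is injective, there is a linear map $\Xi\colon\Lie_t\to\C^d$ with $u_t(\Xi x)=-(1-\beta^2)x_U$. It is bounded on $\K$, and
\[Q(\Xi x,x)=\|x_\perp\|^2+\beta^4\|x_U\|^2+\beta^2(1-\beta^2)\|x_U\|^2=\|x\|_\beta^2.\]
Set $\Psi(x)=\Phi(\Xi(x-x_0),x)$. Then (i) is clear. For large $N$, the Levi form of $\Psi^*\ol D$ is at most $2\|\cdot\|_\beta^2$, which gives (ii). The bound on $N$ depends neither on $F$ nor on $m$.

Finally, in a local trivialization we can write
\[F\bigl(\Phi(\xi,\zeta v+\textstyle\sum y_lf_l)\bigr)=\sum c_{j,I}(\xi)\zeta^jy^I.\]
As $(t+\xi/N,z)$ is a point of $Y$, the functions $c_{j,I}$ of weight less than $\nu$ vanish identically. Substituting $\xi=\Xi(x-x_0)$ gives (iii).

\step{4}{If $\tau$ is small, then $\nu\geq\delta q\tau m$.}
Assume that $\nu<\delta q\tau m$. Since $(p_i)$ is generic in $Y$, we have $\ord_{v_i}(F|_{A_{t_i}})=\nu$ for large $i$. Complete $v_i$ to a basis by $g-1$ of the vectors $e_l$, and pick a non-zero coefficient $c_{j,I}$ of weight $\nu$. Put $J=j+|I|$. By Step~2 we have $J\geq\tau m$. Moreover, $|I|\leq\nu/q<\delta J$, so that $j\geq(1-\delta)J$.

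We estimate $c_{j,I}$ at all places of a number field over which $t_i$ and $v_i$ are defined. At the finite places we use Lemma~\ref{padic}. At the archimedean places we use Lemma~\ref{schwarz}(1) with $r=\sqrt\tau$, in one of two ways. If the corresponding conjugate of $p_i$ lies in $\K$, we apply it to $e^{-m\eta}F\circ\Psi$, with $x_0=0$ and the norm $\|\cdot\|_\beta$. Otherwise we apply it to $e^{-m\eta}F\circ\exp$, with the norm $\|\cdot\|$.

By \ref{K2}, the total contribution of $v_i$ is at most $j\bigl(h_\beta(v_i)+\delta\log(1/\beta)\bigr)$. The coefficient $c_{j,I}$ lies in the fibre of $mb\beta^{-2}H$ at $t_i$. The product formula therefore gives
\begin{align*}
-mb\beta^{-2}\hat h(s(t_i))\leq{}&j\Bigl(h_\beta(v_i)+\delta\log\frac1\beta\Bigr)+|I|\,h_{\ol M}(t_i)\\
&+J\Bigl(\frac12\log\frac1\tau+\sum_{p\leq q}\frac{\log p}{p-1}\Bigr)+2g^2\tau m+m\eta.
\end{align*}
The sum over primes is $O(\log q)=O(\log\ell)$, and $m\eta\leq\tau m\leq J$. Insert \eqref{eq:short}, divide by $J$, and let $i\to\infty$. We get
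\[0\leq\frac12\Bigl(1-(1-\delta)\gamma\Bigl(\frac kw-2\delta\Bigr)\Bigr)\log\frac1\tau+c_4\log\ell.\]
By \eqref{eq:gamma}, this is false for small $\tau$.

\step{5}{The contradiction.}
For large $i$ we have $F(x_i)\neq0$. The finite places contribute non-negatively to the height of $x_i$ computed with $F$. So the average of $m\eta-\log\|F\|$ over the conjugates of $x_i$ is at most $m\eta+m\,h_{\ol D}(x_i)$. This function is non-negative and lower semicontinuous. Equidistribution therefore gives
\begin{equation}\label{eq:jensen}
\int_{\A(\C)}\bigl(m\eta-\log\|F\|\bigr)\,d\mathsf m_\A\leq m\eta.
\end{equation}

Let $(t,[v])\in\K$ be such that \eqref{eq:periods} holds at $t$. Decompose $x\in\Lie_t$ as $x_1+x_2$, where $x_1\in\C v$ and $x_2$ is orthogonal to $v$ for $\|\cdot\|_\beta$. Consider the ellipsoid
\[\mathcal E=\Bigl\{x\ \Big|\ \frac{\|x_1\|_\beta^2}q+\|x_2\|_\beta^2\leq\frac{\delta\tau}{28}\Bigr\}.\]
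For $x\in\mathcal E$, apply Step~3 with $x_0=x$, and then Lemma~\ref{schwarz}(2) with $a=2m$. By Step~4,
\[\log\|F(\exp_tx)\|-m\eta\leq14m\cdot\frac{\delta\tau}{28}-\frac\nu q\leq-\frac{\delta\tau m}2.\]

The diameter of $\mathcal E$ for $\|\cdot\|_\beta$ is at most $2\sqrt{q\tau}$. Since $\gamma\mu<1$, this is less than $c_0\beta^\mu=c_0\tau^{\gamma\mu/2}$ for small $\tau$. So $\exp_t$ is injective on $\mathcal E$. The volume of $\mathcal E$ for $\|\cdot\|$ is a constant multiple of $q\,\tau^g\beta^{-2d}=q\theta$. Hence its image has Haar measure at least $c_5q\theta$.

By \ref{K3} and Fubini's theorem, the left side of \eqref{eq:jensen} is at least $c_2c_5q\theta\cdot\delta\tau m/2$. As $\eta=c_3\theta\tau\ell$ and $q=\ell^2$, we obtain
\[\tfrac12c_2c_5\delta\,\ell^2\leq c_3\ell.\]
This is false for small $\tau$, and Theorem~\ref{B} is proved. \qed

\begin{remark}\label{rmk:UZ}
Let $X$ be a subvariety of positive dimension of a fixed abelian variety $A$. Its smooth locus carries a tautological section, for which $u$ is the inclusion of $T_X$ in $\Lie\,A$. If $X$ has small points, Theorem~\ref{B} with $\F=W=T_X$ gives $\mu=1$. So some non-zero vector of $\Lie\,A$ is tangent to $X$ at every smooth point, and the stabilizer of $X$ has positive dimension. Passing to the quotient recovers the theorem of Ullmo and Zhang.
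\end{remark}

\section{The relative Bogomolov conjecture}\label{sec:app}

\subsection{Reduction to non-degenerate sections}

\begin{art}
Let $X\subset\A$ dominate $S$. We freely replace $X$ by a smooth variety \'etale over it, and we regard it as the base of the tautological section. We may then assume that there is a level structure, and hence a modular map $\iota\colon X\to\mathfrak A$ to the universal polarized abelian variety. The height $\hat h$ factors through $\iota$, and the map $u$ factors through $d\iota$.

We need the following case of Gao's criterion \cite[Theorem~1.1]{Gao}. A non-torsion subvariety of dimension at most $g$ is non-degenerate if the modular map is generically finite on it and the geometric generic fibre of the abelian scheme over its base is simple.
\end{art}

\begin{proposition}\label{reduction}
Assume that $\A/S$ has irreducible monodromy. Let $X$ be a non-torsion subvariety which dominates $S$, has small points, and satisfies $\dim\iota(X)\leq g$. Let $\F\subset T_X$ be a non-zero subbundle on which $d\iota$ is injective. If $W$ bounds $\F$, then
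\[\dim\iota(X)\cdot\rk W\geq g\cdot\rk\F.\]
\end{proposition}

\begin{proof}
After shrinking $X$, we may assume that $X'=\iota(X)$ is a smooth variety and that $X\to X'$ is smooth. Choose a locally closed subvariety $Z\subset X$ which is \'etale over $X'$. Then $X'$ has small points, and hence so does $Z$. By Gao's criterion, $X'$ and $Z$ are non-degenerate.

The monodromy group over $X'$ contains the one over $X$, which has finite index in the one over $S$. So Lemma~\ref{slope} shows that $X'$, and therefore $Z$, has Betti slope $\dim X'/g$. The isomorphism $T_Z\simeq\iota^*T_{X'}$ identifies $\F|_Z$ with a subbundle of $T_Z$. This subbundle is bounded by $W|_Z$, because $u$ factors through $d\iota$. Now apply Theorem~\ref{B} to $Z$.
\end{proof}

\subsection{Kodaira--Spencer classes}

For a tangent vector $\xi$ of the base at $t$, we regard its Kodaira--Spencer class $\KS(\xi)\in H^1(A_t,\OO)\otimes\Lie_t$ as a linear map $H^1(A_t,\OO)^\vee\to\Lie_t$.

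\begin{lemma}\label{KS}
Let $\F\subset T_X$ be a subbundle. Let $\mathcal I\subset\Lie$ be a subbundle containing the images of all the $\KS(\xi)$ with $\xi\in\F$. After shrinking $X$, the bundle $\F$ is bounded by a subbundle of rank at most $\rk\mathcal I+\rk\F$.
\end{lemma}

\begin{proof}
Let $\xi\in\F_t$. The tangent vectors of $\A_X$ along $A_t$ which lie over $\xi$ form a commutative algebraic group $E_\xi$. It is an extension of $A_t$ by $\Lie_t$, and its class is $\KS(\xi)$. The push-out of this extension to $\Lie_t/\mathcal I_t$ splits. So there is a unique algebraic homomorphism
\[\varrho\colon E_\xi\to\Lie_t/\mathcal I_t\]
which extends the projection on $\Lie_t$.

Over $\C$, the map $\pr$ modulo $\mathcal I_t$ is a continuous homomorphism with the same property. Its difference with $\varrho$ factors through the compact group $A_t(\C)$, so it is zero. Hence $u(\xi)\equiv\varrho(ds(\xi))$ modulo $\mathcal I_t$, where $s$ is the tautological section.

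Construct $\varrho$ at the generic point of $X$, for each vector of a basis of $\F$, and spread out. The inverse image in $\Lie$ of the span of the vectors $\varrho(ds(\xi))$ then bounds $\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We may assume that $\dim X<g$. Put $d=\dim\iota(X)$. The abelian scheme may be isotrivial only if its monodromy is finite, which is excluded, so $d\geq1$.

(1) Lift the given tangent vector to $X$, and let $\F$ be the line that it spans. As its Kodaira--Spencer class is non-zero, $d\iota$ is injective on $\F$. By Lemma~\ref{KS}, $\F$ is bounded by a subbundle of rank at most $\rho+1$. Proposition~\ref{reduction} gives $d(\rho+1)\geq g$.

(2) Let $\F$ be a complement of $\ker d\iota$, so that $\rk\F=d$. Write $\Lie=\Lie^+\oplus\Lie^-$ for the eigenspaces, of ranks $r$ and $r'$. The map $\KS(\xi)$ commutes with the action of the field. In its source, the eigenspace with the same character as $\Lie^-$ has rank $r$. So the component of $\KS(\xi)$ in $\Lie^-$ has rank at most $r$.

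We may thus take $\rk\mathcal I\leq r+dr$ in Lemma~\ref{KS}. Proposition~\ref{reduction} gives $r+dr+d\geq g=r+r'$, that is, $d(r+1)\geq r'$.
\end{proof}

\subsection{Covers of the line}

The next lemma is a form of Rauch's variational formula. We identify $\Lie_t$ with $H^0(C_t,\Omega^1)^\vee$.

\begin{lemma}\label{rauch}
Let $(R,\partial)$ be a free branch point of $(\phi,\mathfrak d)$, spread out over a variety \'etale over $S$. Assume that $g\geq1$, and let $W\subset\Lie$ be the line which annihilates $H^0(C_t,\Omega^1(-R))$. Then, after shrinking the base, $\KS(\partial)$ has rank one, and $W$ bounds the line spanned by $\partial$ for the section $[\mathfrak d]$.
\end{lemma}

\begin{proof}
Fix an embedding of $\Qb$ into $\C$. Restrict to a small integral curve of $\partial$, with coordinate $t=\phi(R)$. Outside a disc around $R$, the map $\phi$ identifies the curves $C_t$ with each other, and $\mathfrak d$ is constant under this identification.

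Let $\omega_t$ be a holomorphic family of holomorphic differentials, and let $\omega'_t$ be its derivative with $\phi$ held fixed. On the disc, use the coordinate $z$ with $z^2=\phi-t$, and write $\omega_t=df_t$. Then
\[\omega'_t=d\Bigl(\frac{\partial f_t}{\partial t}-\frac1{2z}\frac{\partial f_t}{\partial z}\Bigr).\]
So $\omega'_t$ is holomorphic if $\omega_t$ vanishes at $R$. Otherwise it has a double pole at $R$ and no other pole. In the latter case its cohomology class is not holomorphic, since no function on $C_t$ has a single simple pole. Therefore $\KS(\partial)$ has rank one.

Choose a $1$-chain $\Gamma$ with boundary $\mathfrak d$ which avoids the disc. The Betti coordinates of $[\mathfrak d]$ are given by the class $a(t)\in H_1(C_t,\R)$ such that $\int_\Gamma\omega=\int_{a(t)}\omega$ for all holomorphic $\omega$. Represent homology classes by cycles avoiding the disc, and differentiate along the real axis of $t$. This gives
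\[\int_{a'(t)}\omega_t=\int_\Gamma\omega'_t-\int_{a(t)}\omega'_t.\]
If $\omega_t$ vanishes at $R$, then $\omega'_t$ is holomorphic and the right side is zero. Thus $u(\partial/\partial t)=a'(t)$ lies in $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For (1), let $\F$ be the line spanned by $\partial$. By Lemma~\ref{rauch}, $d\iota$ is injective on $\F$, and $\F$ is bounded by a line. If the section had small points, Proposition~\ref{reduction} would give $\dim S\geq\dim\iota(S)\geq g$. Part (2) follows from Lemma~\ref{rauch} and Theorem~\ref{C}(1) with $\rho=1$.
\end{proof}

\begin{example}\label{ex:hyper}
Let $g\geq2$, and let $Z$ be any variety over $\Qb$ with $\dim Z\leq g-2$. Let $f_z$ be a family of square-free polynomials of degree $2g$ parametrized by $Z$. Let $\alpha$ be a regular function on $Z$ with $f_z(\alpha(z))\neq0$. On the curve
\[C_{z,t}\colon\ y^2=(x-t)f_z(x),\qquad f_z(t)\neq0,\]
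let $P$ and $\ol P$ be the points with $x=\alpha(z)$. Then there is $\varepsilon>0$ such that the pairs $(z,t)$ with $\hat h([P-\ol P])\leq\varepsilon$ are not Zariski dense in $Z\times\mathbb A^1$.

Indeed, $t$ is a free branch point, and it remains to check the other two hypotheses of Theorem~\ref{A}. The section is not zero, but it vanishes along $t=\alpha(z)$, where the curve is smooth. So it is not torsion.

When $t$ turns around a root of $f_z$, the monodromy is the square of the transvection along a vanishing cycle. These $2g$ cycles form a basis of $H_1(C_{z,t},\R)$, and any two of them have intersection number $\pm1$. A non-zero subspace which is stable under non-zero powers of all these transvections contains one of the cycles, and hence all of them. So the monodromy is irreducible.

After sending $\alpha(z)$ to infinity, $[P-\ol P]$ is the class whose torsion governs the polynomial Pell equation studied in \cite{MZ}. The bound on $\dim Z$ is the one in the conjecture, and the roots of $f_z$ may move arbitrarily with $z$.
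\end{example}

\end{document}
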